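\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathbf M}
\newcommand{\D}{\mathcal D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rtr}{\operatorname{Re\,tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Stable varifolds in quaternionic symmetric spaces]{Stable varifolds in quaternionic Grassmannians and symplectic groups}
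\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all integral varifolds which are stable, in the sense of Lawson and Simons, in the quaternionic Grassmannians and in the groups $Sp(n)$, for every rank and every dimension. They are exactly the finite sums of Schubert varieties. No orientation, regularity or minimizing property is assumed. As applications we classify the stable cycles with integral or finite cyclic coefficients, and the closed stable submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

Lawson and Simons \cite{LS} called a current stable if its mass does not decrease, for small times, along the flow of any vector field. They proved that the stable integral cycles of complex projective space are the algebraic cycles. Our first aim is to solve the corresponding classification problem in two families of symmetric spaces of unbounded rank, the quaternionic Grassmannians and the compact symplectic groups. We show that the stable integral varifolds in these spaces are the finite sums of Schubert varieties (Theorem \ref{T:main}). Our second aim is to deduce that a closed connected stable submanifold is a sub-Grassmannian, or a translate of a standard subgroup $Sp(m)$.

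In higher rank the second variation leaves a very large set of tangent planes undecided, and it cannot give this classification by itself (Example \ref{E:product}). Each of our spaces, however, is homogeneous under a noncompact group $G$. The mass of the translates of a varifold is a superharmonic function on the symmetric space of $G$, so it is constant if it has a local minimum. This is shown in section 2. In section 3 we deduce that the tangent planes of a stable varifold are those of Schubert varieties, and in section 4 we integrate this condition on the regular set. In section 5 we show that a Schubert variety splits off from the varifold as soon as it carries some mass; this removes any need to control the singular set. Closed submanifolds are treated in section 6.

The summation of second variations over gradient fields goes back to Simons \cite{S} and Lawson--Simons \cite{LS}. Howard--Wei \cite{HW} and Ohnita \cite{O1} applied it to the remaining spaces of rank one, and Ohnita \cite{O2} used it to exclude stable currents of low degree in several spaces of higher rank. For products of rank one spaces see \cite{TU,CR}. The second variation of totally geodesic submanifolds was determined by means of Casimir operators by Chen--Leung--Nagano \cite{CLN} and Ohnita \cite{O2}; see also \cite{Tn}. Some Schubert varieties are classically known to minimize volume, for instance the subspaces of $\HH P^n$ \cite{Be} and $Sp(1)\subset Sp(n)$ \cite{Ts}. We know of no published classification of the stable currents in an irreducible compact symmetric space of rank greater than one. Section 4 is a quaternionic counterpart of the Schubert rigidity theorems of Walters, Bryant \cite{Br}, Hong \cite{Ho} and Robles--The \cite{RT}. The cut-off argument of section 5 is modelled on the extension theorem of Skoda \cite{Sk} and El Mir \cite{EM}.

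\section{Stability of varifolds}

Let $M$ be a closed Riemannian manifold and $p\ge1$. We regard an integral $p$-varifold $V$ as a finite measure on the bundle of $p$-planes of $M$. We write $\M(V)$ for its mass, $\|V\|$ for its weight measure, and $|X|$ for the varifold of a rectifiable set $X$.

\begin{definition}[cf. \cite{LS}]\label{D:stable}
$V$ is \emph{stable} if for every smooth vector field on $M$, with flow $\phi_t$, there is $\epsilon>0$ such that $\M(\phi_{t\#}V)\ge\M(V)$ for $|t|<\epsilon$. A rectifiable cycle or a closed immersed submanifold is stable if its associated varifold is.
\end{definition}

A stable varifold is stationary, and every local minimizer of mass is stable.

For quaternionic matrices put $\ip XY=\Rtr X^*Y$. In the Grassmannian $\Gr_k(\HH^{k+l})$ we use the base point $o=\HH^k\oplus0$ and the chart $X\mapsto P_X=\{(x,Xx)\}$, where $X$ is an $l\times k$ matrix. The metric is the $Sp(k+l)$-invariant one which equals $\ip{\ }{\ }$ at $o$. From now on $M$ is one of the following spaces, $G$ is the indicated group, $K=G\cap Sp(k+l)$ and $T=T_oM$.

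\smallskip
(G) $M=\Gr_k(\HH^n)$ with $n=k+l$ and $k,l\ge1$. Here $G=GL_n(\HH)$, and $T$ consists of all $l\times k$ matrices.

\smallskip
(S) $k=l=n$, and $M$ is the set of $n$-planes which are isotropic for the Hermitian form $x^*y'+y^*x'$ on $\HH^n\oplus\HH^n$. Here $G=Sp(n,n)$ is the group of this form, and $T=\mathfrak{sp}(n)$ consists of the skew-Hermitian matrices. Diagonalizing the form identifies $M$ with the set of graphs of elements of $Sp(n)$, and $K$ with $Sp(n)\times Sp(n)$. Thus $M$ is the group $Sp(n)$ with a bi-invariant metric.
\smallskip

A minimal parabolic subgroup $B$ of $G$ is the stabilizer of a complete flag in $\HH^{k+l}$, self-dual in case (S). It has finitely many orbits in $M$, which are cells. Their closures, for all choices of $B$, are the \emph{Schubert varieties}. We use the following standard facts (cf. \cite{Ta,DKV}).

(a) A Schubert variety is defined by conditions $\dim(P\cap F_i)\ge r_i$, where the $F_i$ are members of the flag, isotropic in case (S).

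(b) The complement of the open cell in a Schubert variety $X$ is a union of cells of codimension at least three. So $X$ carries a cycle $[X]$, defined up to sign. For fixed $B$ the classes of these cycles form a basis of $H_*(M;\ZZ)$.

(c) $G=KB$. Hence, up to the connected isometry group $K$, there are only finitely many Schubert varieties.

\begin{theorem}\label{T:main}
Let $M$ be a quaternionic Grassmannian or a group $Sp(n)$. An integral $p$-varifold $V$ in $M$ is stable if and only if
$$V=m_1|X_1|+\dots+m_r|X_r|,$$
where the $m_j$ are positive integers and the $X_j$ are $p$-dimensional Schubert varieties, with respect to arbitrary flags.
\end{theorem}

The proof will be completed in section 5. We begin with a numerical invariant of a tangent plane. Embed $T$ isometrically in $\mathfrak{sp}(n)$ by
$$\hat X=\frac1{\sqrt2}\begin{pmatrix}0&-X^*\\X&0\end{pmatrix}\ \text{ in case (G)},\qquad \hat X=X\ \text{ in case (S)}.$$
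Let $E=\CC^{2n}$ be $\HH^n$ with its complex symplectic form $\omega$. We identify $\mathfrak{sp}(n)\otimes\CC$ with $S^2E$, so that $x^2$ is the endomorphism $w\mapsto\omega(x,w)x$. We also view $xy\in S^2E$ as the quadratic polynomial $(xy)(v)=\omega(x,v)\omega(y,v)$. The complex bilinear extension of the inner product is $\ip XY=-\frac12\tr_{\CC}XY$, and $\ip X{v^2}=\frac12X(v)$.

For a $p$-plane $U\subset T$ with orthonormal basis $(e_i)$ put
$$\delta(U)=p+\sum_{i,j}\Rtr(\hat e_i\hat e_j\hat e_i\hat e_j),\qquad q_U(v)=\sum_i\hat e_i(v)^2 .$$
The function $\delta$ is invariant under the isotropy group of $o$ in $K$. We extend it to all tangent planes of $M$ by the action of $K$.

\begin{lemma}\label{L:delta}
We have $\delta(U)\ge0$, with equality if and only if $q_U=0$. In that case $\sum_i\hat e_iY\hat e_i=\hat\Pi Y$ for all $Y\in\mathfrak{sp}(n)$, where $\hat\Pi$ is the orthogonal projection onto $\hat U$.
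\end{lemma}

\begin{proof}
Put $\Theta Y=-\sum\hat e_iY\hat e_i$, so that $\delta(U)=\tr\hat\Pi(\hat\Pi+\Theta)$. A symmetric operator $H$ on $\mathfrak{sp}(n)$ is determined by $\ip{Hv^2}{w^2}$, and so may be regarded as a quadrilinear form on $E$. The inner product $\tr HH'$ is a multiple of the full contraction by $\omega$, which is invariant under permutations of the four arguments. Hence total symmetrization $H\mapsto H^s$ is an orthogonal projection. Writing $X(v,w)=-\omega(v,Xw)$ for the polarization of $X(v)$, we have
$$\ip{\hat\Pi v^2}{w^2}=\frac14\sum\hat e_i(v)\hat e_i(w),\qquad \ip{\Theta v^2}{w^2}=\frac12\sum\hat e_i(v,w)^2 .$$
The sum of these is three times the symmetrization of the first. Thus $\hat\Pi+\Theta=3\hat\Pi^s$ and $\delta(U)=3|\hat\Pi^s|^2$. Finally $\hat\Pi^s$ is the polarization of $q_U/4$.
\end{proof}

Let $\mathfrak p$ be the space of Hermitian matrices in the Lie algebra $\mathfrak g$ of $G$. Its elements are
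$$A=\begin{pmatrix}A_1&Z^*\\Z&A_2\end{pmatrix},\qquad Z\in T,$$
with $A_1,A_2$ Hermitian and $A_2=-A_1$ in case (S). We give $\mathfrak p$ the inner product $\ip{\ }{\ }$ in case (G) and $\frac12\ip{\ }{\ }$ in case (S). Denote by $J_U(g)$ the Jacobian of $g\in G$ along a tangent plane $U$.

\begin{lemma}\label{L:lap}
If $A$ runs through an orthonormal basis of $\mathfrak p$, then
$$\sum_A\frac{d^2}{dt^2}\Big|_{t=0}J_U(\exp tA)=-4\,\delta(U).$$
\end{lemma}

\begin{proof}
By $K$-invariance we may assume $U\subset T$. Let $H_{ij}$ be the blocks of $\exp2tA$. The squared length of the image of $X\in T$ under $\exp tA$ is $\Rtr(H_{11}^{-1}X^*H'X)$, where $H'=H_{22}-H_{21}H_{11}^{-1}H_{12}$. Expanding in $t$ gives
$$H'XH_{11}^{-1}=(1+2tS+2t^2S^2-2t^2S')X+O(t^3),$$
where $SX=A_2X-XA_1$ and $S'X=XZ^*Z+ZZ^*X$. If $\Pi$ is the projection of $T$ onto $U$, the second derivative of the Jacobian is therefore
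\begin{equation}\label{e:jac}
(\tr\Pi S)^2+2\big(\tr\Pi S^2-|\Pi S\Pi|^2-\tr\Pi S'\big).
\end{equation}

If $C$ runs through an orthonormal basis of the Hermitian $m\times m$ matrices and $Z$ through one of the skew-Hermitian matrices, then
$$\sum CYC=2(\Rtr Y)I-Y^*,\qquad \sum Z^*Z=(2m+1)I .$$
Moreover $\sum\ip CY^2=\frac12(|Y|^2+\Rtr Y^2)$. Put
$$a=\sum e_i^*e_i,\qquad b=\sum e_ie_i^*,\qquad \tau=\sum_{i,j}\Rtr(e_i^*e_je_i^*e_j),$$
and note that $\sum|e_i^*e_j|^2=|b|^2$ and $\sum|e_ie_j^*|^2=|a|^2$. In case (G), let $A_1$, $A_2$ and $\sqrt2Z$ run separately through orthonormal bases. In case (S), where $a=b$, do the same with $A_1$ and $Z$. The sums over $A$ are
$$\begin{array}{c|cccc}
&\sum(\tr\Pi S)^2&\sum|\Pi S\Pi|^2&\sum S^2&\sum S'\\[2pt]\hline
\text{(G)}&|a|^2+|b|^2&\frac12(|a|^2+|b|^2)+\tau&2n-2&2n\\[2pt]
\text{(S)}&4|a|^2&2|a|^2+2\tau&4n&4n+2
\end{array}$$
Thus \eqref{e:jac} sums to $-4p-2\tau$ in case (G) and to $-4p-4\tau$ in case (S). Since $\delta(U)-p$ equals $\tau/2$ and $\tau$ respectively, the lemma follows.
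\end{proof}

For a varifold $V$ put $\mu(g)=\M(g_\#V)=\int J_U(g)\,dV$. This is a function on the symmetric space $K\backslash G$, whose geodesics are the curves $K\exp(tA)g$. It is real analytic, because $J_U(g)$ is analytic in $(U,g)$ and $U$ ranges over a compact manifold. Lemma \ref{L:lap}, applied to $g_\#V$, gives
\begin{equation}\label{e:super}
\Delta\mu(g)=-4\int\delta\;d(g_\#V)\le0 .
\end{equation}

\begin{proposition}\label{P:const}
If $V$ is stable, then $\mu$ is constant. If $\mu$ is constant, then $\delta(g_*U)=0$ for every $g\in G$ and every plane $U$ in the support of $V$.
\end{proposition}

\begin{proof}
Suppose $V$ is stable and $\mu$ is not constant. Let $h$ be the first nonzero homogeneous term in the Taylor series of $\mu(\exp A)-\mu(1)$. Stability along the flows $\exp tA$ gives $h\ge0$ on $\mathfrak p$. Since $A$ is a normal coordinate, the term of lowest order in \eqref{e:super} shows that $h$ is superharmonic for the Euclidean Laplacian. As $h(0)=0$, the minimum principle gives $h=0$, a contradiction. The second assertion follows from \eqref{e:super} and the continuity of $\delta\ge0$.
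\end{proof}

\section{Tangent planes of stable varifolds}

In this section we identify $T$ with its image in $\mathfrak{sp}(n)$. Let $L$ be the block diagonal group $GL_k(\HH)\times GL_l(\HH)$ in case (G), and $GL_n(\HH)$ in case (S). It acts on $T$ by $X\mapsto gXg^*$, which is the action induced from $E$ on $S^2E$. These maps are differentials of elements of $G$ fixing $o$. Proposition \ref{P:const} thus leads us to the compact $L$-invariant set
$$\mathcal S=\{U\subset T:\ \dim U=p,\ q_{gU}=0\text{ for all }g\in L\}.$$

Write $E=E_1\oplus\dots\oplus E_n$, where the complex $2$-plane $E_a$ is the $a$-th coordinate line of $\HH^n$, and write $v=\sum v_a$ accordingly. Then $T$ is the orthogonal sum of the \emph{boxes} $T_{ab}$, the real forms of $E_aE_b\subset S^2E$. Here $a\le k<b$ in case (G), and $(a,b)$ is any unordered pair in case (S). A box has dimension $4$ if $a\ne b$ and dimension $3$ if $a=b$.

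A \emph{staircase} is a set $\D$ of boxes which is closed under increasing either index within its range. Put $U_\D=\bigoplus_{(a,b)\in\D}T_{ab}$. This plane is invariant under the lower triangular subgroup of $L$. By the Iwasawa decomposition, its $L$-orbit is a single orbit of the compact group $L_0=L\cap Sp(n)$.

\begin{proposition}\label{P:stair}
Every $U\in\mathcal S$ is an $L_0$-translate of some $U_\D$.
\end{proposition}

\begin{proof}
(I) \emph{The closure $\mathcal C$ of $L\cdot U$ contains some $U_\D$.} Choose $\lambda_1<\dots<\lambda_n$ so that the sums $\lambda_a+\lambda_b$ are distinct for distinct boxes, and put $g_t=\operatorname{diag}(e^{t\lambda_a})$. For $U'\in\mathcal C$, the limit of $g_tU'$ as $t\to\infty$ lies in $\mathcal C$ and is a sum of subspaces of boxes. Among the members of $\mathcal C$ of this form, choose $U_0$ so that its $p$-vector has the largest weight under $g_t$. A lower triangular unipotent element of $L$ adds to this $p$-vector only terms of larger weight. These must vanish, since otherwise another limit would contradict the choice of $U_0$. So all such elements fix $U_0$.

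Different boxes contribute to $q_{U_0}$ in different multidegrees in $v_1,\dots,v_n$. Hence the quadratic form of the projection onto $U_0\cap T_{ab}$ vanishes on all the vectors $v_av_b$. These fill the null cone of $T_{ab}\otimes\CC$, so the projection is a multiple of the identity of $T_{ab}$. Thus $U_0$ is a sum of boxes, and by the invariance just proved $U_0=U_\D$ for a staircase $\D$.

\smallskip
(II) \emph{Linearization.} Let $\mathcal O=L\cdot U_0=L_0\cdot U_0$, and let $Q$ be the stabilizer of $U_0$ in $L$. Identify $T/U_0$ with $U_0^\perp$, and let $\Pi_0$ be the projection onto $U_0$. The linearization of the equation $q=0$ at $U_0$, in the direction $D\in\Hom(U_0,T/U_0)$, is
\begin{equation}\label{e:lin}
\big(D\Pi_0v^2\big)(v)=0\qquad(v\in E).
\end{equation}
Let $\mathcal Z$ be the space of those $D\in\Hom(U_0,T/U_0)\otimes\CC$ all of whose $Q$-translates satisfy \eqref{e:lin}. It is a $Q$-module, and it contains $T_{U_0}\mathcal O\otimes\CC$ because $\mathcal O\subset\mathcal S$.

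Suppose $U\notin\mathcal O$. Then there are planes $U_j\in\mathcal S\setminus\mathcal O$ converging to $U_0$. Moving them by $L_0$, we may assume that $U_0$ is a point of $\mathcal O$ nearest to $U_j$. A subsequence approaches $U_0$ in a direction $D\neq0$ normal to $\mathcal O$. For $g\in Q$ the planes $gU_j\in\mathcal S$ approach $U_0$ in the direction $g\cdot D$. Hence $D\in\mathcal Z$. It therefore suffices to prove that $\mathcal Z=T_{U_0}\mathcal O\otimes\CC$.

\smallskip
(III) \emph{The blocks of an element of $\mathcal Z$.} The space $\mathcal Z$ is spanned by weight vectors for the positive diagonal matrices, whose basic weights we denote by $\varepsilon_a$. A block $T_{ab}\to T_{a'b'}$ has weight $\varepsilon_{a'}+\varepsilon_{b'}-\varepsilon_a-\varepsilon_b$. It contributes to \eqref{e:lin} in multidegree $\varepsilon_{a'}+\varepsilon_{b'}+\varepsilon_a+\varepsilon_b$. The weight and the multidegree together determine both boxes. Consequently every block $D'$ of every element of $\mathcal Z$ satisfies
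\begin{equation}\label{e:block}
\big(D'(v_av_b)\big)(v)=0\qquad(v\in E).
\end{equation}
If the two boxes have no common index, this forces $D'=0$.

So let $D\in\mathcal Z$ have weight $\varepsilon_c-\varepsilon_d$. Its blocks are maps $D_a:T_{ad}\to T_{ac}$, complexified, where $a$ lies in
$$I=\{a:(a,d)\in\D,\ (a,c)\notin\D\}.$$
The left side of \eqref{e:block} maps the space of all such blocks onto the polynomials of the corresponding multidegree. The dimensions of these two spaces are $16$ and $12$ if $a\ne c,d$, and $12$ and $8$ otherwise. So the solutions of \eqref{e:block} form a $4$-dimensional space. The derivations of $S^2E$ induced by $\Hom(E_d,E_c)$ give a $4$-dimensional space of solutions, since $\omega(v_a,v)=0$. Hence each $D_a$ is induced by some $\varphi_a\in\Hom(E_d,E_c)$.

\smallskip
(IV) \emph{The maps $\varphi_a$ coincide.} Suppose $\varphi_a\ne\varphi_{a'}$ with $a<a'$ in $I$. After subtracting from $D$ the element of $T_{U_0}\mathcal O\otimes\CC$ induced by $\varphi_a$, we may assume that $\varphi_a=0$ and $\varphi_{a'}=\varphi\ne0$. Take $0\ne\psi\in\Hom(E_a,E_{a'})$. It lies in the complexified Lie algebra of $Q$, so $\psi D-D\psi\in\mathcal Z$. This element sends $v_av_d$ to a nonzero multiple of $D_{a'}((\psi v_a)v_d)$. Since $\omega(v_d,v)=0$, equation \eqref{e:block} for it reads
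$$\omega(\psi v_a,v_{a'})\,\omega(\varphi v_d,v_c)=0 .$$
Both factors are nonzero polynomials, which is a contradiction. Thus $D$ is induced by a single element of $\Hom(E_d,E_c)$, and it lies in $T_{U_0}\mathcal O\otimes\CC$.
\end{proof}

We say that a tangent plane of $M$ is of \emph{Schubert type} if it is a $K$-translate of a member of $\mathcal S$. These planes form finitely many compact $K$-orbits, each containing some $U_\D$, and $\delta$ vanishes on them. By Proposition \ref{P:const}, every plane in the support of a stable varifold is of Schubert type.

\section{Rigidity of Schubert varieties}

\begin{proposition}\label{P:rigid}
Let $\Sigma$ be a connected smooth immersed submanifold of $M$ whose tangent planes are all of Schubert type. Then $\Sigma$ maps by a local diffeomorphism into one orbit of a parabolic subgroup of $G$.
\end{proposition}

\begin{proof}
The tangent planes of $\Sigma$ lie in a single $K$-orbit, say that of $U_\D$. On a small connected open set choose a smooth map $\gamma$ into $K$ with $\gamma(x)o=x$ and $\gamma(x)_*U_\D=T_x\Sigma$. Write
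$$\gamma^{-1}d\gamma=\begin{pmatrix}\alpha&\kappa\\\theta&\beta\end{pmatrix},$$
and regard the blocks as complex matrices of twice the size. The moving frame consists of vectors $e_a$ $(1\le a\le2k)$, which span $x$, and vectors $f_b$ $(1\le b\le2l)$. Each quaternionic index gives a pair of complex indices, which we call \emph{partners}. We regard $\D$ as a set of pairs $(a,b)$ of complex indices, and put
$$\D_a=\{d:(a,d)\in\D\},\qquad \D^b=\{c:(c,b)\in\D\}.$$
These are final segments which increase with the index, and they are equal for partners. In case (S) we take $(f_b)$ dual to $(e_a)$ under the invariant complex symplectic form. Then $\theta$ and $\kappa$ are symmetric, $\beta=-{}^t\alpha$, and $\D$ is symmetric.

We have $\theta_{ba}=0$ for $(a,b)\notin\D$. The other entries of $\theta$ form a basis of the complexified cotangent space, apart from the symmetry in case (S). By \emph{row} $b$ and \emph{column} $a$ we mean the nonzero entries of $\theta$ in that row or column. For $(a,b)\notin\D$ the structure equation gives
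\begin{equation}\label{e:struct}
\sum_{c\in\D^b}\theta_{bc}\wedge\alpha_{ca}+\sum_{d\in\D_a}\beta_{bd}\wedge\theta_{da}=0 .
\end{equation}

We shall use the following observation, and its analogue for columns.

\smallskip
$(*)$ \emph{If $b,b'$ are partners and $\sum\theta_{bc}\wedge\xi_c=\sum\theta_{b'c}\wedge\xi_c=0$, with sums over $c\in\D^b$, then all the $1$-forms $\xi_c$ vanish.}
\smallskip

\noindent Indeed, by Cartan's lemma $\xi_c$ lies in the span of each of the two rows. These rows have no common entry, except possibly $\theta_{bb'}$ in case (S). In that event $\xi_c=t_c\theta_{bb'}$. The first equation gives $t_c=0$ for $c\ne b'$, and the second gives $t_c=0$ for $c\ne b$.

\smallskip
(I) Let $(a,b)\notin\D$. We claim that $\alpha_{ca}$ lies in the span of column $a$ for $c\in\D^b$. In case (S), if $b$ is $a$ or its partner, then \eqref{e:struct} for $(a,a)$ reads $\sum\theta_{ac}\wedge\alpha_{ca}=0$, and Cartan's lemma applies. Otherwise rows $b$ and $b'$ have no entry in common with column $a$. We restrict \eqref{e:struct} for $b$ and $b'$ to the common kernel of column $a$, and apply $(*)$ there. This proves the claim. In the same way $\beta_{bd}$ lies in the span of row $b$ for $d\in\D_a$. Thus
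$$\alpha_{ca}=\sum_{d\in\D_a}\Omega^a_{cd}\theta_{da},\qquad \beta_{bd}=-\sum_{c\in\D^b}\theta_{bc}\tilde\Omega^b_{cd},$$
with $\tilde\Omega^b_{cd}=\Omega^b_{dc}$ in case (S). Substitution in \eqref{e:struct} gives $\Omega^a_{cd}=\tilde\Omega^b_{cd}$ whenever
\begin{equation}\label{e:link}
(a,b)\notin\D,\qquad(c,b)\in\D,\qquad(a,d)\in\D .
\end{equation}
Fix $(c,d)$. If $(a_1,b_1)$ and $(a_2,b_2)$ satisfy \eqref{e:link} and $a_1\le a_2$, then so does $(a_1,b_2)$. Hence the common value $\Omega_{cd}$ does not depend on $(a,b)$. Put $\Omega_{cd}=0$ if no $(a,b)$ satisfies \eqref{e:link}. In case (S) the matrix $\Omega$ is symmetric.

\smallskip
(II) Replace $\gamma$ by $\gamma\left(\begin{smallmatrix}1&\Omega\\0&1\end{smallmatrix}\right)$. This leaves $\theta$ unchanged and replaces $\alpha,\beta$ by $\alpha-\Omega\theta$, $\beta+\theta\Omega$. In the new frame
\begin{equation}\label{e:flat}
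\alpha_{ca}=0\ \text{ if }\D_c\not\subset\D_a,\qquad \beta_{bd}=0\ \text{ if }\D^d\not\subset\D^b .
\end{equation}
These conditions and the prescribed zeros determine $\Omega$ uniquely, and they do not distinguish partners. So $\Omega$ is fixed by the conjugation which defines $G$ in its complexification, and the new $\gamma$ takes values in $G$.

If $\D_c\not\subset\D_a$, then $(\alpha\wedge\alpha)_{ca}=0$ by \eqref{e:flat}. The equation $d\alpha_{ca}=0$ therefore gives $\sum_{d\in\D_a}\kappa_{cd}\wedge\theta_{da}=0$, and the same holds for the partner of $a$. By $(*)$,
\begin{equation}\label{e:kappa}
\kappa_{cd}=0\quad\text{if }\D_c\not\subset\D_a\text{ and }d\in\D_a .
\end{equation}

\smallskip
(III) Let $F_a$ be the quaternionic subspace spanned by the $e_c$ with $\D_c\subset\D_a$ and the $f_d$ with $d\in\D_a$. By \eqref{e:flat} and \eqref{e:kappa}, the differentials of these vectors take values in $F_a$. So the $F_a$ are constant, and they form a flag. In case (S), either $F_a$ is the whole space, or $F_a^\perp=F_b$, where $b$ is the largest index outside $\D_a$. Hence in both cases the stabilizer $R$ of the flag is a parabolic subgroup of $G$.

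Since $\gamma(x)\gamma(x_0)^{-1}\in R$, our open set lies in the orbit $R\cdot x_0$. An element of the Lie algebra of $R$ maps $e_a$ into $F_a$. So the tangent space of the orbit at $x$ is contained in $T_x\Sigma$, and the two are equal.

Finally, the flag does not depend on the choice of $\gamma$. Regard tangent vectors at $x$ as linear maps from $x$ to $\HH^{k+l}/x$. Then $x\cap F_a$ consists of those $e\in x$ for which $(T_x\Sigma\otimes\CC)e$ has complex dimension at most $\#\D_a$. Moreover $F_a$ is spanned by the spaces $x\cap F_a$ as $x$ varies in an open set, because $de_a\equiv\sum f_d\theta_{da}$ modulo $x\cap F_a$. As $\Sigma$ is connected, one flag and one orbit serve for all of $\Sigma$.
\end{proof}

\section{Stability of Schubert varieties}

We now pass from the regular set to the whole varifold. Cycles will be rectifiable, with coefficients in $\Gamma=\ZZ$ or $\ZZ/m$. Three facts from geometric measure theory are needed.

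(A) A nonzero stationary integral varifold is, near some point of its support, a constant multiple of a smooth submanifold \cite[Section 8]{Al}.

(B) Suppose that, in an open set, a stationary integral $p$-varifold or a $p$-cycle is supported on a relatively closed, connected, orientable $p$-dimensional submanifold. Then it is a constant multiple of that submanifold there (\cite[41.1]{Si}, \cite[4.1.31]{F}, \cite{DH}).

(C) Every class in $H_p(M;\Gamma)$ contains a cycle of least mass (\cite[4.4, 5.1.6]{F}, \cite{DH}).

Let $W$ be an $l$-plane in $\HH^{k+l}$, isotropic in case (S), and put $D_W=\{P\in M:P\cap W\ne0\}$. For $P\notin D_W$ let $u(P)=\Rtr\log C_P$, where $C_P$ is the compression to $P$ of the orthogonal projection onto the Euclidean orthogonal complement of $W$. Then $u$ is smooth on $M\setminus D_W$ and tends to $-\infty$ at $D_W$.

\begin{lemma}\label{L:polar}
If $U$ is a $p$-plane at a point of $M\setminus D_W$ and $\delta(U)=0$, then $\tr_U\nabla^2u\ge-2p$.
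\end{lemma}

\begin{proof}
We may assume that the point is $o$. Then $W=\{(Zy,y)\}$ with $Y=Z^*\in T$, and
\begin{align*}
u(P_X)&=u(o)+2\Rtr\log(1-ZX)-\Rtr\log(1+X^*X)\\
&=u(o)-2\Rtr ZX-\Rtr(ZX)^2-|X|^2+O(|X|^3).
\end{align*}
The Christoffel symbols of the chart vanish at $o$, because $X\mapsto-X$ is an isometry. Hence $\tr_U\nabla^2u=-2p-2\sum\Rtr(Ze_iZe_i)$. The last sum is a positive multiple of $\sum\Rtr(\hat Y\hat e_i\hat Y\hat e_i)$, which equals $-|\hat\Pi\hat Y|^2$ by Lemma \ref{L:delta}.
\end{proof}

\begin{lemma}\label{L:split}
Let $V$ be a stationary integral varifold with $\delta=0$ almost everywhere, and let $X$ be a Schubert variety. Then $V\res X$ and $V\res(M\setminus X)$ are stationary. If $V$ is the varifold of a cycle $\mathcal T$, then $\mathcal T\res X$ is a cycle.
\end{lemma}

\begin{proof}
We first treat $D_W$ in place of $X$. Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[0,\infty)$. Put $\eta_j(t)=\eta(t+j)$. The field $\eta_j(u)\nabla u$ extends by zero to a smooth field on $M$. Stationarity and Lemma \ref{L:polar} give
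$$\int\eta_j'(u)|\nabla^Uu|^2\,dV=-\int\eta_j(u)\tr_U\nabla^2u\,dV\le2p\,\M(V).$$
The $\|V\|$-measure of $\{-j-1<u<-j\}$ tends to zero, since these sets are disjoint. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:cut}
\int\eta_j'(u)|\nabla^Uu|\,dV\longrightarrow0 .
\end{equation}
For a vector field $\xi$, apply stationarity to $\eta_j(u)\xi$ and let $j\to\infty$. This shows that $V\res(M\setminus D_W)$ is stationary, and hence so is $V\res D_W$. For a cycle, \eqref{e:cut} and the slicing inequality give levels $t_j\to-\infty$ such that the mass of $\partial(\mathcal T\res\{u>t_j\})$ tends to zero. So $\mathcal T\res(M\setminus D_W)$ and $\mathcal T\res D_W$ are cycles.

Next, $X$ is an intersection of sets $D_W$. Indeed, let $P\notin X$. By (a), one of the conditions $\dim(P\cap F)\ge r$ defining $X$ fails for $P$. Choose $F'\subset F$ of codimension $r-1$ with $F'\cap P=0$, and extend $F'$ to a complement $W$ of $P$. In case (S) both $F'$ and $P$ are isotropic, and $W$ can be taken isotropic. Every member of $X$ meets $F'$, so $X\subset D_W$, while $P\notin D_W$.

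Countably many of these sets have intersection $X$. We apply the first part to them successively and pass to the limit, which is a limit in mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}: necessity]
A stable varifold is stationary, and its tangent planes are of Schubert type. We prove the conclusion for every integral varifold $V\ne0$ with these two properties.

By (A), $V$ is a multiple of a smooth connected submanifold $\Sigma$ in some open set. Since the planes of Schubert type form a closed set, Proposition \ref{P:rigid} applies to $\Sigma$. An orbit of a parabolic subgroup is a finite union of Schubert cells. Hence a nonempty open part of $\Sigma$ lies in a $p$-dimensional Schubert variety $X_1$.

By Lemma \ref{L:split}, the nonzero varifold $V\res X_1$ is stationary. By (B) it is a constant multiple of the open cell of $X_1$, and the rest of $X_1$ has $p$-dimensional measure zero. Thus $V\res X_1=m_1|X_1|$ with $m_1\ge1$ an integer. The remainder $V\res(M\setminus X_1)$ is again stationary and integral, with tangent planes of Schubert type. By (c), its mass is smaller than that of $V$ by at least a positive constant depending only on $M$. The process therefore ends after finitely many steps.
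\end{proof}

Sufficiency will be obtained together with the version for cycles.

\begin{theorem}\label{T:cycles}
Let $\Gamma=\ZZ$ or $\ZZ/m$. A $p$-cycle in $M$ with coefficients in $\Gamma$ is stable if and only if it is a finite sum $\sum m_j[X_j]$, where $m_j\in\Gamma$ and the $X_j$ are $p$-dimensional Schubert varieties. Each $[X_j]$ has least mass in its class in $H_p(M;\Gamma)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:cycles} and of sufficiency in Theorem \ref{T:main}]
The open cells are connected analytic manifolds, so distinct $p$-dimensional Schubert varieties meet in a set of $p$-dimensional measure zero. Let $\mathcal T$ be a stable cycle. By the necessity just proved, it is carried by finitely many such varieties $X_j$. By Lemma \ref{L:split} and (B), $\mathcal T\res X_j=m_j[X_j]$. This proves one implication.

Let $X$ be a Schubert variety, and let $\mathcal T$ be a cycle of least mass homologous to $[X]$. It is stable, so $\mathcal T=\sum m_j[X_j]$ with distinct $X_j$ and $m_j\ne0$. By (b) and (c), one of the $X_j$ is a $K$-translate of $X$. Hence $\M(\mathcal T)\ge\operatorname{vol}X$, and $[X]$ is minimizing.

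It follows that no flow decreases the volume of a Schubert variety. Since mass is additive, every varifold $\sum m_j|X_j|$ with $m_j>0$ is stable, and so is every cycle $\sum m_j[X_j]$.
\end{proof}

\section{Consequences}

By a \emph{standard submanifold} of $M$ we mean a set $\{P\in M:F'\subset P\subset F''\}$, where in case (S) the subspace $F'$ is isotropic and $F''=F'^\perp$. These are the sub-Grassmannians in case (G), and the translates $g_1Sp(m)g_2$ of the block subgroups in case (S). They are simply connected Schubert varieties.

\begin{theorem}\label{T:smooth}
Let $\Sigma$ be a closed connected immersed submanifold of positive dimension in a quaternionic Grassmannian or in $Sp(n)$.

{\rm(1)} $\Sigma$ is stable if and only if it is an embedded standard submanifold.

{\rm(2)} Suppose that $\Sigma$ is minimal, that its second variation is nonnegative, and that each of its Jacobi fields is the normal part of a Killing field. Then $\Sigma$ is an embedded standard submanifold.
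\end{theorem}

\begin{proof}
Standard submanifolds are stable by Theorem \ref{T:main}. For the other assertions we first show that $\mu(g)=\operatorname{vol}(g\Sigma)$ is constant. In (1) this is Proposition \ref{P:const}.

In (2), the second variations along an orthonormal basis of $\mathfrak p$ are nonnegative, and by \eqref{e:super} their sum is nonpositive. So the normal part of every $A\in\mathfrak p$ is a Jacobi field, and hence is the normal part of an element of the Lie algebra $\mathfrak k$ of $K$. The elements of $\mathfrak g$ tangent to $\Sigma$ thus form a subalgebra $\mathfrak h$ with $\mathfrak g=\mathfrak k+\mathfrak h$. The corresponding connected group $H$ only reparametrizes $\Sigma$, so $\mu$ is constant on $KH$. This set contains a neighborhood of the identity, and $\mu$ is analytic. So $\mu$ is constant.

By Propositions \ref{P:const} and \ref{P:rigid}, $\Sigma$ maps by a local diffeomorphism into an orbit of the stabilizer $R$ of a flag $(F_a)$. The group $R$ is connected and $\Sigma$ is compact, so the orbit is compact and $\Sigma$ covers it. Take a minimal parabolic subgroup $B\subset R$. A compact orbit of $R$ contains the zero-dimensional cell of $B$, which is a member of a complete flag refining $(F_a)$. Hence the orbit lies in $\{P\in M:F'\subset P\subset F''\}$ for two consecutive members $F',F''$ of $(F_a)$, where $0$ and the whole space are allowed.

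The group $R$ induces on $F''/F'$ the full linear group in case (G), and the full group of the Hermitian form in case (S). So the orbit is this standard submanifold. As it is simply connected, the covering is a diffeomorphism.
\end{proof}

\begin{example}\label{E:product}
Write $\HH^4=\HH^2\oplus\HH^2$. The planes $\ell_1\oplus\ell_2$, with one line in each summand, form a totally geodesic submanifold $\HH P^1\times\HH P^1$ of $\Gr_2(\HH^4)$. It is not standard, so it is not stable.

Nevertheless its second variation is nonnegative. By the criterion of Chen, Leung and Nagano \cite[Theorem 2.1]{CLN}, one has to check that every irreducible $Sp(2)\times Sp(2)$-module of normal fields has Casimir eigenvalue at least that of the normal Killing fields. The latter form the tensor product of the two standard representations. The normal space is $\Hom(\ell_1,\ell_2^\perp)\oplus\Hom(\ell_2,\ell_1^\perp)$, with complements taken in the summands. By Frobenius reciprocity, every module which occurs is nontrivial on both factors. The standard representation has the smallest Casimir eigenvalue among the nontrivial representations of $Sp(2)$, so the criterion is satisfied.
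\end{example}

\begin{remark}
The example shows that Theorems \ref{T:main} and \ref{T:smooth}(1) become false if Definition \ref{D:stable} is weakened to nonnegativity of the second variation. Under that weaker hypothesis \eqref{e:super} still gives $\delta=0$ on all tangent planes. We do not classify such submanifolds here, except under the additional assumption in Theorem \ref{T:smooth}(2).
\end{remark}

\begin{remark}
The necessity in Theorem \ref{T:main} used only stationarity and the inequality of Definition \ref{D:stable} for the finite-dimensional space $\mathfrak p$ of vector fields. These conditions already imply that no diffeomorphism isotopic to the identity decreases the mass.
\end{remark}

\end{document}
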